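\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\Ad{\mathbb{A}}
\newcommand\Nm{\mathrm{N}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fI{\mathfrak{I}}
\newcommand\fJ{\mathfrak{J}}
\newcommand\fM{\mathfrak{M}}
\newcommand\fS{\mathfrak{S}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
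\newcommand\eps{\varepsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title[Manin's conjecture in complexity one]{Manin's conjecture for generalised Ch\^atelet surfaces and torus actions of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the conjectures of Batyrev, Manin and Peyre, with a power saving, for geometrically rational varieties over number fields on which a torus, split or not, acts with orbits of codimension one. We assume that the degenerate fibres of the quotient map lie over rational points and that at most one of them is non-reduced. This covers the quartic del Pezzo surface of type $2\mathbf{A}_1$ treated by Loughran, and the surfaces $x^2-ay^2=F(u,v)z^2$ with $F$ a product of arbitrarily many distinct linear forms. The main tool is an asymptotic formula for polynomial correlations of norm forms.
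\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety of Picard rank $\rho$ over a number field $k$. An adelic metric on a big line bundle $L$ defines a height $H_L$, and for $U\subset X$ open we put
$$N_{U,L}(B)=\#\{x\in U(k):H_L(x)\le B\}.$$
Our metrics are locally Lipschitz at the infinite places and locally constant at the finite ones, as is the case for the usual height on projective space. Let $a_L$ be the least real number for which $a_LL+K_X$ lies in the closed effective cone, and let $b_L$ be the codimension of the smallest face containing this class. The conjectures of \cite{FMT89,BM90} ask for a formula
$$N_{U,L}(B)\sim cB^{a_L}(\log B)^{b_L-1},$$
and Peyre \cite{Pey95,Pey03} has predicted the value of $c$ when $L=-K_X$.

Loughran \cite{Lou12} proved such a formula over $\QQ$ for the singular quartic del Pezzo surface
$$S:\quad x_0x_1=x_2^2,\qquad x_3x_4=x_2(x_1-x_0).$$
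He showed that $c_SB(\log B)^5(1+o(1))$ points off its eight lines have height at most $B$. The minimal resolution of $S$ is the conic bundle $xy=uv(v^2-u^2)z^2$. His proof uses a divisor problem for the four linear forms giving the singular fibres, solved by a method which does not extend beyond four forms.

We start instead from the action of $\mathbb{G}_m$ on $S$. Suppose that $X$ is geometrically rational, that $X(k)\ne\emptyset$, and that a $k$-torus of dimension $\dim X-1$ acts faithfully on $X$. The invariant rational functions define a map $\varphi:X\dashrightarrow\PP^1$. By its \emph{fibres} we mean the members of the corresponding pencil of divisors.

\begin{theorem}\label{thm:main}
Let $X$ be as above, and let $\Sigma\subset\PP^1(k)$ be a finite set of at least three points. Assume that every geometric fibre not lying over $\Sigma$ is integral, and that at most one fibre is non-reduced. Let $U$ be the complement of the fibres over $\Sigma$ and of the invariant prime divisors which dominate $\PP^1$.

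Then for every big adelically metrised line bundle $L$ there are $\delta>0$ and a polynomial $P_L$ of degree exactly $b_L-1$ such that
$$N_{U,L}(B)=B^{a_L}P_L(\log B)+O(B^{a_L-\delta}).$$
The class $-K_X$ is big, and for $L=-K_X$ the leading coefficient of $P_L$ is Peyre's constant.
\end{theorem}

Neither the torus nor the Picard group has to be split, and weak approximation may fail. Our main example is the following. Let $a\in k^\times$, and let $F\in k[u,v]$ be a product of $2g\ge4$ pairwise non-proportional linear forms over $k$. The equation
\begin{equation}\label{eq:chatelet}
x^2-ay^2=F(u,v)z^2
\end{equation}
defines a smooth conic bundle in a $\PP^2$-bundle over $\PP^1$. All its fibres are reduced, and the torus $x^2-ay^2=1$ acts on it.

\begin{corollary}\label{cor:chatelet}
Let $X$ be given by \eqref{eq:chatelet}, with $X(k)\neq\emptyset$, and let $U=\{zF\ne0\}$. For every anticanonical height we have
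$$N_{U,-K_X}(B)=BP(\log B)+O(B^{1-\delta}).$$
The polynomial $P$ has degree $2g+1$ if $a$ is a square and degree $1$ otherwise, and its leading coefficient is Peyre's constant.
\end{corollary}

Taking $a=1$ and $F=uv(v^2-u^2)$, we obtain Loughran's theorem with all its lower order terms and a power saving, over every number field. Theorem~\ref{thm:main} also applies to the minimal resolutions of the cubic surfaces
$$x_0(x_1^2-ax_2^2)=(x_3-e_1x_0)(x_3-e_2x_0)(x_3-e_3x_0),$$
for distinct $e_i\in k$. These have type $2\mathbf{A}_2$, and the only non-reduced fibre of $(x_0:x_3)$ lies over $x_0=0$.

When $g=2$ and $k=\QQ$, the leading term for non-square $a$ is due to de la Bret\`eche, Browning and Peyre \cite{BBP12} for $a=-1$; for general Ch\^atelet surfaces see Woo \cite{Woo24}. For $g\ge3$ we know of no published anticanonical asymptotic formula. The qualitative theory over $\QQ$ is due to Browning, Matthiesen and Skorobogatov \cite{BMS14}, lower bounds for many conic bundles are given in \cite{FLS18}, and some other heights are treated in \cite{FL17}. Theorem~\ref{thm:main} is an analogue in complexity one of the theorem of Batyrev and Tschinkel \cite{BT98} on toric varieties. Some spherical varieties with a single torsor equation are handled in \cite{BBDG24}.

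The universal torsors over $X$ are given by equations
$$a_iN_i(t_i)=b+P_i(w)\qquad(1\le i\le n),$$
where the $N_i$ are norm forms of \'etale algebras. Theorem~\ref{thm:norm} counts their solutions with a power saving. For split algebras this is a restricted divisor problem. For linear $P_i$ and $k=\QQ$, formulae with a relative error $o(1)$ were proved by Matthiesen \cite{Mat12} for the divisor function and by Browning and Matthiesen \cite{BrM17} for norms from fields. Those proofs use the inverse theorem for the Gowers norms, which we replace by an elementary bilinear estimate. By different means, Leung and Pandey \cite{LP26} recently obtained a power saving for the divisor function on the quartic form $u^4+v^4$.

Our exponent $\delta$ is very small and we do not compute it. We have also not been able to remove the two hypotheses on the fibres. Without either of them one meets divisor problems for irreducible binary forms of arbitrarily large degree.

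Section~\ref{sec:norm} treats the correlation problem. Section~\ref{sec:useful} collects facts about torsors and polytopes, and Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}.

\medskip
\textbf{Notation}: We write $d=[k:\QQ]$, $\fo$ for the ring of integers, $\Ad$ for the ad\`eles, and $k_\infty=k\otimes\RR$. The symbol $\Nm$ denotes the absolute norm, taken to be non-negative. Every lattice has a fixed $\ZZ$-basis, with supremum norm $|\cdot|$. That of $\fo$ is $\zeta_1=1,\zeta_2,\dots,\zeta_d$, and $[V]=\{x\in\fo:|x|\le V\}$. Haar measures give a lattice covolume $1$ and its completions volume $1$. We write $\EE$ for an average and $e(x)=e^{2\pi ix}$. The Lipschitz norm is the sum of the supremum norm and the Lipschitz constant. The \emph{divisor bound} says that a fixed \'etale algebra has $O(B^\eps)$ integers of size $B^{O(1)}$ with a given non-zero absolute norm.

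\subsection{The leading constant}\label{sec:constant}
Give $\fa=\Hom(\Pic X,\RR)$ the measure for which $\Hom(\Pic X,\ZZ)$ has covolume $1$, and let $\cC\subset\fa$ be the dual of the effective cone. Peyre's constant is
$$c_X=\alpha(X)\beta(X)\,\tau\big(X(\Ad)^{\Br}\big),$$
where
$$\alpha(X)=\rho\vol\{y\in\cC:\langle y,-K_X\rangle\le1\},\qquad\beta(X)=\#H^1(k,\Pic\overline X).$$
To define $\tau$, let $\prod_\fp\mathcal L_\fp(s)$ be the Artin $L$-function of $\Pic\overline X$ and let $\mathcal L^*$ be its leading coefficient at $s=1$. The metric on $-K_X$ gives local measures $\tau_v$, and $\tau=\mathcal L^*\tau_\infty\prod_\fp\mathcal L_\fp(1)^{-1}\tau_\fp$. The usual power of the discriminant is contained in our normalisation of Haar measure.

\section{A correlation problem for norm forms}\label{sec:norm}
Fix $\kappa>0$, integers $m\ge1$ and $n\ge2$, and non-zero \'etale $k$-algebras $E_1,\dots,E_n$, with maximal orders $\cO_i$ and norms $N_i:E_i\to k$. Write $t=(w,t_1,\dots,t_n)$ for a point of $\Lambda=\fo^m\times\prod_i\cO_i$. Let $Y$ be the variety
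\begin{equation}\label{eq:Y}
a_iN_i(t_i)=b+P_i(w)\qquad(1\le i\le n).
\end{equation}
Here the $a_i\in\fo$ are non-zero, and the $P_i\in\fo[w]$ are distinct polynomials of bounded degree without constant term. As $t$ determines $b$, we omit $b$ from the coordinates.

For $v$ a prime or $v=\infty$, let $\sigma_v$ be the Leray measure on $Y(k_v)$. Explicitly, if the image of $\phi_i(t_i)\,dt_i$ under $a_iN_i$ has density $\varrho_i$, then
\begin{equation}\label{eq:leray}
\int_{Y(k_v)}\phi_0(w)\prod_i\phi_i(t_i)\,d\sigma_v=\iint\phi_0(w)\prod_i\varrho_i(b+P_i(w))\,db\,dw.
\end{equation}

Let $T$ be a linear map which multiplies each coordinate of $w$, and each field factor of each $E_i$, by its own real number in $[B^\kappa,B^{1/\kappa}]$. We write $t/T$ for $T^{-1}t$. A polynomial $P$ has \emph{scale} $V$ if $P(Tt)=VP(t)$. We suppose, for some $M$ and some $R\ge2$, that
\begin{itemize}
\item the $N_i$ and all monomials in the $P_i$ have scales in $[M/R,M]$;
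\item the $a_i$ and the coefficients of the $P_i$ lie in $[R]$.
\end{itemize}
Let $\cH$ be $M^d$ times the determinant of $T$ on the $w$-space $k_\infty^m$.

\begin{theorem}\label{thm:norm}
There is $\delta>0$ for which the following holds when $R\le B^\delta$. Let $q\le R$ be a positive integer, let $r\in\Lambda$, and let $W$ be a real function supported in $|t|\le1$ with Lipschitz norm at most $R$. Then
$$\sum_{\substack{t\in Y(\fo),\ t\equiv r\ (q)\\ N_1(t_1)\cdots N_n(t_n)\ne0}}W(t/T)=\fS\int_{Y(k_\infty)}W(t/T)\,d\sigma_\infty+O(\cH B^{-\delta}),$$
where $\fS=\prod_\fp\sigma_\fp\{t\in Y(\fo_\fp):t\equiv r\ (q)\}$. The exponent and the implied constant depend only on $k$, $\kappa$, $m$, the $E_i$ and the bound for the degrees.
\end{theorem}

We call a quantity \emph{negligible} if, for some $\delta>0$, it is $O(B^{-\delta})$ whenever $R\le B^\delta$. This property survives taking positive powers, and multiplying by anything which is $O(R^{O(1)}B^\eps)$ for all $\eps>0$. A \emph{small power} of $B$ is $B^\beta$ with $\beta>0$ fixed and sufficiently small. The exponent $\delta$ may depend on $\beta$.

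We often use the following consequence of dividing a lattice into cubes of side $u$. If $\phi$ is supported in $|t|\le R$ with Lipschitz norm at most $R$, and $\psi$ has period $u$, then
\begin{equation}\label{eq:riemann}
\frac1{\det T}\sum_t\phi(t/T)\psi(t)=\EE\psi\int\phi+O\big(R^{O(1)}u\|\psi\|_\infty B^{-\kappa}\big).
\end{equation}

\subsection{Some multiplicative functions}\label{sec:model}
Fix $i$ and drop it from the notation. Let $V$ be the scale of $N$. Let $W$ now be a real function on $E\otimes\RR$ of Lipschitz norm at most $R$, supported where $|t|\le R$ and $\Nm t\ge1/R$. Put
$$f(x)=\sum_{t\equiv r\ (q),\ aN(t)=x}W(t/T)\qquad(x\in\fo).$$
The image of $W(t/T)\,dt$ under $aN$ has density $\fJ(x/V)$, where $\fJ$ is the density of the image of $W(t)\,dt$. On the support of $W$ all archimedean components of $t$ lie between $R^{-O(1)}$ and $R^{O(1)}$ in absolute value. Moreover, for $u\in k_\infty^\times$, the value $\fJ(u^{[E:k]}x)$ is the integral of $W(ut)$ over the fibre above $x$. Hence $\fJ$ has Lipschitz norm $R^{O(1)}$ and is supported in $0<|x|\le R^{O(1)}$.

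For an ideal $\fm$ put
$$A_\fm(x)=\sum_\chi\chi(-x)\,\EE_{t\equiv r\ (q)}\,\chi(aN(t)),$$
where $\chi$ runs over the additive characters of $\fo$ of conductor $\fm$. This is multiplicative in $\fm$. Our model for $f$ is
$$f_Q(x)=\frac{\fJ(x/V)}{[\cO:q\cO]}\sum_{\Nm\fm\le Q}A_\fm(x).$$
Let $\Delta$ be the product of $aq[E:k]$ and the discriminant of $\cO$. Let $\varrho_\fp$ be the density of $aN(t)$ for $t$ uniform in $r+q\cO_\fp$.

\begin{lemma}\label{lem:local}
For $j\ge1$ we have
$$\varrho_\fp(x)\ll|\Delta|_\fp^{-O(1)}(1+\ord_\fp x)^{O(1)},\qquad A_{\fp^j}(x)\ll|\Delta|_\fp^{-O(1)}j^{O(1)}\frac{\Nm(x,\fp^j)}{\Nm\fp^j}.$$
If $Q\le B$, then $f$ and $f_Q$ are $O(R^{O(1)}B^\eps)$.
\end{lemma}
\begin{proof}
The $t\in\cO_\fp$ with $\ord_\fp N(t)=l$ form at most $(l+1)^{[E:k]}$ cosets of $\cO_\fp^\times$, each of measure at most $\Nm\fp^{-l}$. The norm maps each of them uniformly onto a coset of $N(\cO_\fp^\times)$, which has bounded index in $\fo_\fp^\times$. This gives the first bound.

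We have $A_{\fp^j}=\varrho^{(j)}-\varrho^{(j-1)}$, where $\varrho^{(j)}$ is the average of $\varrho_\fp$ over classes modulo $\fp^j$. So $A_{\fp^j}\ll|\Delta|_\fp^{-O(1)}j^{O(1)}$. Now $\varrho_\fp$ is invariant under multiplication by norms of units congruent to $1$ modulo $q$. If $\fp\mid\Delta$, Hensel's lemma shows that these norms include $1+\fp^l$ for some $l\ll\ord_\fp\Delta$. Then $A_{\fp^j}(x)=0$ unless $\ord_\fp x\ge j-l$, which suffices. If $\fp\nmid\Delta$, these norms fill $\fo_\fp^\times$. Then $A_{\fp^j}$ is supported on $\fp^{j-1}$, has mean zero, and is constant on $\fp^{j-1}\setminus\fp^j$. Its value there is $-A_{\fp^j}(0)/(\Nm\fp-1)$, as required. The last assertion follows from the divisor bound.
\end{proof}

Now make this construction for each $i$, with weights $W_i$. Let $W_0(w)$ be supported in $|w|\le R$ with Lipschitz norm at most $R$.

\begin{lemma}\label{lem:model}
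Fix $s\geq 2$, and let $Q\le Q_1$ be small powers of $B$.

\textup{(i)} The sum
$$\sum_{w\equiv r\ (q)}W_0(w/T)\sum_b\prod_if_{i,Q}(b+P_i(w))$$
differs from the main term of Theorem~\ref{thm:norm} for the weight $W_0W_1\cdots W_n$ by a negligible multiple of $\cH$. All but finitely many factors of $\fS$ are $1+O(\Nm\fp^{-3/2})$.

\textup{(ii)} For $g=f_{Q_1}-f_Q$, the following quantity is negligible:
$$V^{-d(s+1)}\sum_{x\in\fo,\ h\in\fo^s}\ \prod_{\omega\in\{0,1\}^s}g(x+\omega\cdot h).$$
\end{lemma}
\begin{proof}
Consider the multiplicative function
$$\mathcal A(\fm_1,\dots,\fm_n)=\EE_{w\equiv r\ (q)}\EE_b\prod_iA_{i,\fm_i}(b+P_i(w)).$$
Let $\Delta$ now be the product of the previous $\Delta$'s and of one non-zero coefficient from each $P_i-P_{i'}$. Take $\fm_i=\fp^{j_i}$ with $j=\max j_i\ge1$. Averaging the bound of Lemma~\ref{lem:local} over $b$ gives $\mathcal A\ll|\Delta|_\fp^{-O(1)}j^{O(1)}\Nm\fp^{-j}$.

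If $j=1$ and $\fp\nmid\Delta$, then in fact $\mathcal A\ll\Nm\fp^{-2}$. Indeed $\mathcal A$ vanishes when only one $j_i$ is positive. Otherwise we use $A_{i,\fp}(x)\ll1_{\fp\mid x}+\Nm\fp^{-1}$, and the fact that $\fp$ divides two of the $b+P_i(w)$ with probability $O(\Nm\fp^{-2})$. Taking the Euler product, we find that
\begin{equation}\label{eq:series}
\sum_{\fm_1,\dots,\fm_n}|\mathcal A(\fm_1,\dots,\fm_n)|\,\Nm(\fm_1\cdots\fm_n)^{1/(8n)}\ll R^{O(1)}.
\end{equation}
Since $\varrho^{(j)}\to\varrho_\fp$ in $L^n$, formula \eqref{eq:leray} identifies the Euler factors of $[\Lambda:q\Lambda]^{-1}\sum\mathcal A$ with those of $\fS$.

Expand the sum in (i) and apply \eqref{eq:riemann} in the variables $(b/M,w/T)$. Up to an error $\cH(RQ)^{O(1)}B^{-\kappa}$, we obtain the stated main term with the series truncated to $\Nm\fm_i\le Q$. The integral is $O(R^{O(1)}\cH)$, so \eqref{eq:series} allows us to complete the series. For (ii) we make the same calculation with the $2^s$ polynomials $\omega\cdot h$. Only ideals with $Q<\Nm\fm_\omega\le Q_1$ occur, so \eqref{eq:series} shows that the main term is negligible too.
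\end{proof}

\subsection{Polynomial patterns}
Let $g$ be a real function on a lattice, supported in a box $\cB$ centred at $0$. Put $\partial_hg(z)=g(z)g(z+h)$, and iterate this when $h$ is a tuple. The Gowers norms are defined by
$$\|g\|_{U^s}^{2^s}=(\#\cB)^{-s-1}\sum_{z,h_1,\dots,h_s}\partial_hg(z),$$
with the usual conjugations for complex functions. We use their standard properties: the triangle and Gowers--Cauchy--Schwarz inequalities, the bound $\|g\|_{U^s}\ll\|g\|_{U^{s+1}}$, and invariance under multiplication by a character when $s\ge2$. Enlarging $\cB$ by a factor $R^{O(1)}$ will never matter.

We also need the box inequality. Let $y_1,\dots,y_s$ be independent random variables, and let $b_i(y)$ be bounded by $1$ and not involve $y_i$. Then
\begin{equation}\label{eq:box}
\Big|\EE\,F(y)\prod_ib_i(y)\Big|^{2^s}\le\EE\prod_{\omega\in\{0,1\}^s}F(y_1^{\omega_1},\dots,y_s^{\omega_s}).
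\end{equation}
Here $y_i^0,y_i^1$ are independent copies of $y_i$, and the factors with $|\omega|$ odd are conjugated.

A \emph{correlation sequence of order $s$} on a lattice is a function
$$D(z)=\EE_{x\in\Gamma}\prod_{i=1}^sF_i(x+u_i(z)),$$
where $\Gamma$ is any finite abelian group, the $u_i$ are homomorphisms to $\Gamma$, and $F_i:\Gamma\to[-1,1]$. Translating $x$ by $-u_s(z)$ and applying Cauchy--Schwarz in $x$ gives
\begin{equation}\label{eq:vdc}
|\EE_{z\in\cB}\,g(z)D(z)|^2\ll\EE_{h\in2\cB}|\EE_{z\in\cB}\,\partial_hg(z)D_h(z)|,
\end{equation}
where $D_h$ is formed by deleting $F_s$ and replacing each other $F_i$ by $\partial_{u_i(h)-u_s(h)}F_i$. Taking suprema over all $D$ of order $s$, we have
\begin{equation}\label{eq:dual}
\sup_D|\EE\,gD|\ll\|g\|_{U^s},\qquad\|g\|_{U^s}^{2^s}\ll\|g\|_\infty^{2^s-1}\sup_D|\EE\,gD|.
\end{equation}
The first bound follows by iterating \eqref{eq:vdc}. For the second, let $\|g\|_\infty=1$, and reduce each coordinate modulo a suitable multiple of the corresponding side of $\cB$, obtaining a group $\Gamma_0$. Take $\Gamma=\Gamma_0^s$, let $u_i$ map to the $i$th factor, and let $F_i(h)$ be the product of $g(\omega\cdot h)$ over those $\omega$ whose first non-zero entry is the $i$th.

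The next lemma is Bergelson's PET induction \cite{Ber87}.

\begin{lemma}\label{lem:pet}
Let $P_1,\dots,P_n$, with $n\ge2$, be polynomial maps over $k$ from an $\fo$-lattice to $\fo^s$, whose differences are non-constant. Let $\fo^s$ act on $\Gamma$ through a homomorphism, let $F_i:\Gamma\to[-1,1]$, and let $\phi$ be real and supported in $\cB$. Put
$$\cS=\EE_{w\in\cB}\,\phi(w)\,\EE_x\prod_iF_i(x+P_i(w)).$$
There are $l\ge0$ and $n'\ge1$, bounded in terms of $n$ and the degrees, such that
$$|\cS|^{2^l}\ll\EE_{h\in(2\cB)^l}\Big|\EE_w\,\partial_h\phi(w)\,\EE_xF_1(x)\prod_{j=1}^{n'}F'_{j,h}(x+L_j(h,w))\Big|.$$
Here $F'_{j,h}:\Gamma\to[-1,1]$. Each $L_j$ is non-zero, and is the part of degree one in $w$ of a bounded integer combination of the $P_i(w+\omega\cdot h)$.
\end{lemma}
\begin{proof}
We transform expressions $\EE_h|\EE_w\,\partial_h\phi(w)\,\EE_x\prod_jF_{j,h}(x+P_j(h,w))|$ in which $F_{1,h}=F_1$ and every difference $P_j-P_{j'}$ involves $w$. Degrees and leading forms refer to $w$ alone. Suppose that the largest degree $e$ of a difference is at least $2$. Choose a pivot $P_*$ with $\deg(P_1-P_*)=e$, and translate $x$ so that $P_*=0$. Let $\nu_i$ count the distinct leading forms of degree $i$ among the other polynomials.

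Cauchy--Schwarz in $x$ removes the pivot and introduces a variable $h'$. It replaces $\partial_h\phi$ by $\partial_{h'}\partial_h\phi$, and each other $P_j$ by the pair $P_j(h,w),P_j(h,w+h')$. When $P_j$ has degree one we merge the two factors into one function. This does not affect $P_1$, and afterwards all differences again involve $w$.

The set of leading forms has not changed. If it has one element, then $e$ has decreased. Otherwise take as the next pivot a polynomial of least degree $i$ whose leading form is not that of $P_1$. Subtracting it lowers $\nu_i$ by one and preserves $\nu_{i'}$ for $i'>i$. So $(e,\nu_e,\dots,\nu_1)$ decreases lexicographically. The number of factors at most doubles at each step, so we reach $e=1$ after a bounded number of steps. Finally translate $x$ so that $P_1=0$, and absorb the terms free of $w$ into the functions.
\end{proof}

By \eqref{eq:dual}, the inner average in the lemma is $\ll\|\partial_h\phi\|_{U^{n'+1}}$. Hence $\cS\ll\|\phi\|_{U^{l+n'+1}}$, as in \cite{FHK13}. Taking $P_i$ to be $aN(t)$ times the $i$th basis vector of $\fo^s$, we get
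\begin{equation}\label{eq:weight}
\EE_{t\in\cB}\,\phi(t)D(aN(t))\ll\|\phi\|_{U^{s'}}
\end{equation}
for every $D$ of order $s\ge2$ on $\fo$, with $s'$ depending only on $s$ and $E$.

We also need a bound in terms of $F_1$. This is a concatenation theorem of the kind introduced by Tao and Ziegler \cite{TZ16}. The proof adapts the quantitative method of Kravitz, Kuca and Leng \cite{KKL24}, which builds on work of Peluse and Prendiville and of Kuca.

\begin{lemma}\label{lem:concat}
Let $P_i,T,M$ be as in Theorem~\ref{thm:norm}, with $R\le B$. Let $f_i:\fo\to[-1,1]$ be supported in $[R^{O(1)}M]$, and let $\phi$ take values in $[-1,1]$ and be supported in $\cB=\{|w/T|\le2\}$. There are bounded $s$ and $C$ such that
$$\Big|\frac1\cH\sum_{w,b}\phi(w)\prod_if_i(b+P_i(w))\Big|^C\ll R^{O(1)}B^\eps\min_i\|f_i\|_{U^s}.$$
\end{lemma}
\begin{proof}
By symmetry it suffices to consider $f=f_1$. We pass to $\Gamma=\fo/V_0\fo$, with an integer $V_0\le R^{O(1)}M$ so large that no wrapping occurs. For probability measures $\mu_1,\dots,\mu_s$ on $\Gamma$ write
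$$[\mu_1,\dots,\mu_s]=\EE_x\,\EE\prod_\omega f(x+y_1^{\omega_1}+\dots+y_s^{\omega_s})\in[0,1],$$
where the $y_i^0,y_i^1$ are independent with law $\mu_i$.

Apply Lemma~\ref{lem:pet}, and let $\lambda_j$ be the law of $L_j(h,y)$ for $y$ uniform in $\cB$. It is a random measure, since it depends on $h$. At the cost of a constant, substitute $w=w_0-y_1-\dots-y_{n'}$ with $y_j\in\cB$ and $w_0\in(n'+1)\cB$. Translate $x$ by $L_1(h,y_0)+\sum_jL_j(h,y_j)$, where $y_0\in\cB$ is one more variable. The weight does not involve $y_0$, and the $j$th factor does not involve $y_j$. So \eqref{eq:box} bounds a power of $\cS$ by a constant times $\EE_h[\lambda_1,\lambda_1,\lambda_2,\dots,\lambda_{n'}]$.

We claim that for any random tuple $(\mu_i)$, with an independent copy $(\mu_i')$, we have
\begin{equation}\label{eq:concat}
\big(\EE[\mu_1,\dots,\mu_s]\big)^{s4^s}\le\EE[\mu_2,\dots,\mu_s,\mu_1*\mu_1',\dots,\mu_1*\mu_s'].
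\end{equation}
By Parseval, $[\mu_1,\dots,\mu_s]$ is the integral of $|\widehat\mu_1|^2$ against a positive measure of mass at most $1$ which does not involve $\mu_1$. Its $s$th power is therefore at most
$$[\mu_1^{*s},\mu_2,\dots,\mu_s]=\EE_xf(x)D(x),\qquad D(x)=\EE\prod_{\omega\ne0}f\Big(x+\sum_i\omega_i(y_i^1-y_i^0)\Big),$$
where $y_1^0,y_1^1$ now have law $\mu_1^{*s}$. By Cauchy--Schwarz, $(\EE[\mu_1,\dots,\mu_s])^{2s}\le\EE\,\EE_xD(x)D'(x)$, with $D'$ formed from the copy.

In $D$ write $y_1^1=z_1+\dots+z_s$, with independent summands of law $\mu_1$. In $D'$ let $z_j'$ be the variable $y_j^0$ if $j\ge2$, and one of the $s$ summands of $y_1^0$ if $j=1$. Translate $x$ by $\sum_iy_i^0+\sum_jz_j'$, where the $y_i^0$ are those of $D$. The factor of $D$ with $\omega=(1,0,\dots,0)$ becomes
$$f\Big(x+\sum_{i\ge2}y_i^0+\sum_j(z_j+z_j')\Big).$$
Each other factor of $D$ omits some $y_i^0$ with $i\ge2$, and each factor of $D'$ omits some pair $(z_j,z_j')$. So \eqref{eq:concat} follows from \eqref{eq:box}.

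Say that a random measure has \emph{depth} $r_0$ if it is a convolution of $r_0$ independent random measures, each distributed as one of the $\lambda_j$. Using \eqref{eq:concat}, we can replace a measure of least depth by several of greater depth. For any fixed $r_0$, we may thus bound a power of $\cS$ by a constant times $\EE[\mu_1,\dots,\mu_s]$, where $s$ is bounded and all depths are at least $r_0$.

Put $K_i=\sum_\chi|\widehat\mu_i(\chi)|^2$. The law of $y_i^1-y_i^0$ is at most $K_i$ times the uniform law, so $[\mu_1,\dots,\mu_s]\le K_1\cdots K_s\|f\|_{U^{s+1}(\Gamma)}^{2^s}$. A number in $[0,1]$ is at most its $s$th root. Hence H\"older's inequality gives
$$\EE[\mu_1,\dots,\mu_s]\le\|f\|_{U^{s+1}(\Gamma)}\max_i\EE K_i\le\|f\|_{U^{s+1}(\Gamma)}\max_j\sum_\chi\Psi_j(\chi)^{r_0},$$
where $\Psi_j(\chi)=\EE_{h,y,y'}\,\chi(L_j(h,y)-L_j(h,y'))\in[0,1]$.

It remains to bound the last sum. Take a monomial $z_1\cdots z_l$ of top degree in $L_j(h,y)-L_j(h,y')$, with repetitions allowed. Its scale $M'$ lies in $[M/R,M]$. The corresponding $l$th derivative of the polynomial is a non-zero $\gamma\in\fo$ with $|\gamma|\ll R$. Write $\chi(\gamma\zeta_i)=e(\beta_i)$. We difference $z_1,\dots,z_{l-1}$ by rational integers and sum $z_l$ along $\zeta_i$. The usual proof of Weyl's inequality \cite[Lemmas 2.2 and 2.4]{Vau97} gives
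$$\Psi_j(\chi)^{2^{l-1}}\ll B^\eps(u^{-1}+B^{-\kappa}+u/M')$$
whenever $\beta_i$ is within $u^{-2}$ of a reduced fraction with denominator $u\le M'$.

Let $1\le Z\le B^\kappa$. By Dirichlet's theorem, the left side is $O(B^\eps/Z)$ unless there are positive integers $u_i\le Z$ with $\|u_i\beta_i\|\le Z/M'$ for all $i$. There are $(RZ)^{O(1)}$ such characters, because the $u_i\gamma\zeta_i$ generate a subgroup of index $(RZ)^{O(1)}$, and $\chi$ has $(RZ)^{O(1)}$ possible values at each of them. Since $\#\Gamma\le B^{O(1)}$, summing over dyadic $Z$ gives $\sum_\chi\Psi_j(\chi)^{r_0}\ll R^{O(1)}B^\eps$ when $r_0$ is large enough.
\end{proof}

\subsection{A bilinear estimate}
We show that averaging a correlation sequence over dilations lowers the Gowers norm which controls it. The scheme is modelled on Peluse's degree lowering \cite{Pel19}. The first lemma is inspired by Jenvey's proof \cite{Jen97} that strongly stationary systems have no irrational eigenvalues.

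We regard characters as homomorphisms to $\RR/\ZZ$. For a character $\theta$ of $\fo$ put $\|\theta\|=\max_i\|\theta(\zeta_i)\|$ and $(c\theta)(z)=\theta(cz)$. Given $P,V\ge2$ and a large constant $C$, let
$$\fM=\{\theta:\|c\theta\|\le P^C/V\text{ for some non-zero }c\in[P^C]\}.$$
Every $\theta\in\fM$ lies within $P^{O(1)}/V$ of a character whose conductor has norm $P^{O(1)}$.

\begin{lemma}\label{lem:spectrum}
Let $u,v_1,\dots,v_l:\fo\to\Gamma$ be homomorphisms, and put $\Pi_a(x)=\prod_jF_j(x+v_j(a))$, with $F_j:\Gamma\to[-1,1]$. For a character $\xi$ of $\Gamma$ put $\xi_a(z)=\xi(u(az))$. If $C$ is large in terms of $l$ and $k$, and $\theta\notin\fM$, then
$$\EE_{a\in[P]}\sum_{\xi:\ \|\xi_a-\theta\|\le1/(10dV)}|\widehat\Pi_a(\xi)|^2\ll P^{-1/2^l}.$$
\end{lemma}
\begin{proof}
For $a\in[P]$ put
$$\psi_a(x)=\EE_{z,z'\in[V]}\,e(-\theta(z-z'))\,\Pi_a\big(x+u(a(z-z'))\big),$$
and put $\psi_a=0$ otherwise. For $a\in[P]$ we have $\widehat\psi_a(\xi)=\widehat\Pi_a(\xi)|\EE_ze(\xi_a(z)-\theta(z))|^2$, so the sum in question is $\ll\EE_a\EE_x\,\Pi_a(x)\psi_a(x)$. Also $|\psi_a|\le1$, and
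\begin{equation}\label{eq:eigen}
\psi_a(x+u(az))=e(\theta(z))\psi_a(x)+O(|z|/V).
\end{equation}

Substitute $a=a_0+\dots+a_l$, with $a_0\in[(l+1)P]$ and the other $a_j\in[P]$, and translate $x$ by $-\sum_jv_j(a_j)$. The $j$th factor of $\Pi_a$ no longer involves $a_j$. By \eqref{eq:box}, the $2^l$th power of our sum is bounded by a constant times the average of
$$I=\EE_x\prod_\omega\psi_{a_\omega}(x+x_\omega),\qquad a_\omega=a_0+\sum_ja_j^{\omega_j},$$
with alternate factors conjugated and with certain shifts $x_\omega$. Translate $x$ by $u(\zeta_i\prod_\omega a_\omega)$. Then \eqref{eq:eigen} gives
$$I=e(\theta(c\zeta_i))I+O(P^{2^l}/V),\qquad c=\sum_\omega(-1)^{|\omega|}\prod_{\omega'\ne\omega}a_{\omega'}.$$
Setting one $a_\omega$ equal to zero shows that $c$ is a non-zero polynomial in $a_0$ and the $a_j^0,a_j^1$. So it vanishes with probability $O(1/P)$. When it does not vanish we have $\|c\theta\|>P^C/V$, and hence $I\ll1/P$.
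\end{proof}

\begin{lemma}\label{lem:bilinear}
Let $g:\fo\to[-1,1]$ be supported in $[V]$, and let $D$ be a correlation sequence of order $s\ge2$. Put $\mathcal E=\|g\|_{U^{s-1}}$ if $s\ge3$, and $\mathcal E=\sup_{\theta\in\fM}|\EE_z\,g(z)e(\theta(z))|$ if $s=2$. Then for some $c=c(s)>0$ we have
$$\EE_{a\in[P]}\big|\EE_{z\in[V]}\,g(z)D(az)\big|\ll P^{-c}+P^{O(1)}\mathcal E^c.$$
\end{lemma}
\begin{proof}
Apply \eqref{eq:vdc} $s-2$ times. For $h=(h_3,\dots,h_s)\in[2V]^{s-2}$, the function $F_1$ is replaced by
$$\Pi_{a,h}(x)=\prod_\omega F_1\Big(x+\sum_{i\ge3}\omega_i(u_1-u_i)(ah_i)\Big),$$
and $F_2$ by a similar function $\Pi_{a,h}'$. Put $u=u_1-u_2$ and $\gamma_h(\theta)=\EE_z\,\partial_hg(z)e(\theta(z))$. By Fourier expansion on $\Gamma$, the $2^{s-2}$th power of our average is
$$\ll\EE_h\EE_a\sum_\xi|\widehat\Pi_{a,h}(\xi)|\,|\widehat{\Pi}'_{a,h}(-\xi)|\,|\gamma_h(\xi_a)|.$$
Fix $h$ and let $0<\eta<1$. The terms with $|\gamma_h(\xi_a)|\le\eta$ contribute at most $\eta$. Those with $\xi_a\in\fM$ contribute at most $\sup_\fM|\gamma_h|$. By the large sieve, a maximal $1/(10dV)$-separated subset of $\{\theta\notin\fM:|\gamma_h(\theta)|>\eta\}$ has $O(\eta^{-2})$ elements. Apply Cauchy--Schwarz and Lemma~\ref{lem:spectrum} at each of them. On average over $a$, the remaining terms then contribute $O(\eta^{-2}P^{-c'})$ for some $c'>0$. We take $\eta=P^{-c'/3}$.

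The function $\gamma_h$ has Lipschitz constant $O(V)$, and $\fM$ contains a $1/(PV)$-net of size $P^{O(1)}$. Therefore
$$\EE_h\sup_\fM|\gamma_h|\ll P^{-1}+P^{O(1)}\sup_{\theta\in\fM}\EE_h|\gamma_h(\theta)|.$$
This finishes the proof for $s=2$. For $s\ge3$, the quantity $\EE_h|\gamma_h(\theta)|^2$ is, up to normalisation, a Gowers inner product of order $s-1$ of copies of $g$ multiplied by characters. So it is $\ll\|g\|_{U^{s-1}}^{2^{s-1}}$.
\end{proof}

\subsection{Comparison with the model}
We return to the function $f$ of Section~\ref{sec:model}. To create a bilinear structure we extract a small prime factor from $t$, as in the criterion of Daboussi and K\'atai \cite{Kat86}. By \eqref{eq:weight} the cost is measured in a Gowers norm rather than in mean square, and this is why we save a power.

\begin{lemma}\label{lem:uniform}
Let $s\ge2$. If $Q$ is a small power of $B$, then $\|f-f_Q\|_{U^s}$ is negligible.
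\end{lemma}
\begin{proof}
We use induction on $s$, for all $\kappa$ at once. We choose powers $Q_1$, $P$, $Q$ of $B$ in this order, each exponent being small in terms of the earlier ones. Let $D$ be any correlation sequence of order $s$, and write $\approx$ for equality up to a negligible multiple of $V^d$. By \eqref{eq:dual} it suffices to show that $\sum_x(f-f_Q)(x)D(x)\approx0$, uniformly in $D$.

First let $f'$ be any function of the same kind as $f$, with $\kappa/2$ and $O(R)$ in place of $\kappa$ and $R$. We mark its data with primes. Let $P'\asymp P^{1/d}$. We claim that
\begin{equation}\label{eq:claim}
\EE_{c\in[P']}\Big|V'^{-d}\sum_x(f'-f'_{Q_1})(x)D(cx)\Big|
\end{equation}
is negligible. For $s\ge3$ this follows from Lemma~\ref{lem:bilinear} and the induction hypothesis.

For $s=2$, let $\theta\in\fM$. Then $e(\theta(x))=\chi(x)e(\theta'(x))$, where the conductor of $\chi$ has norm at most $Q_1$, and $\theta'$ is a real linear form with coefficients at most $Q_1/V'$. By \eqref{eq:riemann}, both $V'^{-d}\sum f'(x)e(\theta(x))$ and the same sum for $f'_{Q_1}$ equal
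$$\frac{\EE_{t\equiv r'\ (q)}\,\chi(aN(t))}{[\cO:q\cO]}\int\fJ'(x)e(V'\theta'(x))\,dx+O\big((RQ_1)^{O(1)}B^{-\kappa/2}\big).$$
So Lemma~\ref{lem:bilinear} again proves the claim.

Let $K$ be a field factor of $E$, of degree $d_K$ over $\QQ$. By the prime ideal theorem for the principal class, there are $\gg P/\log P$ primes $p\in[P,2P]$ of the form $\Nm\varpi$, with $\varpi\in\cO_K$ and $|\varpi|\ll P^{1/d_K}$. Choose one $\varpi$ for each $p$. The pigeonhole principle gives a set $\cP$ of at least $P(RQ)^{-O(1)}$ of these, and $\varpi_0\in\cP$, such that
$$\varpi\equiv\varpi_0\pmod q,\qquad|\varpi-\varpi_0|\ll P^{1/d_K}/Q\qquad(\varpi\in\cP).$$
We let $\varpi$ act trivially on the other factors of $E$. Put $\pi=N_{K/k}\varpi$, so that $\Nm\pi=p$ and $|\pi|\ll P^{1/d}$. We may assume that $P>q$.

Define
$$\nu(t)=\EE_{\varpi\in\cP}\,p\,1_{\varpi\mid t},\qquad\phi(t)=W(t/T)1_{t\equiv r\ (q)}(\nu(t)-1).$$
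To estimate $\|\phi\|_{U^{s'}}^{2^{s'}}$, we expand it, fix an element $\varpi_\omega$ at each vertex of the cube, and use \eqref{eq:riemann}. The mean value which arises is a product over the distinct primes involved. A prime occurring at one vertex gives the factor $0$. A prime occurring at $j\ge2$ vertices gives $O(P^{j-2})$, because any two vertices of a random cube are independent modulo $\varpi$. So the tuples with $l\ge1$ distinct entries contribute $O(P^{2^{s'}-l})$ in all, and
\begin{equation}\label{eq:nu}
\|\phi\|_{U^{s'}}^{2^{s'}}\ll(RQ)^{O(1)}P^{-1}+(RP)^{O(1)}B^{-\kappa}.
\end{equation}
This is negligible.

Now define $f'$ using the class $r'=\varpi_0^{-1}r$ and the weight $W(\varpi_0t/T)$. Put $p_0=\Nm\varpi_0$. The element $\varpi_0p_0^{-1/d_K}$ of $K\otimes\RR$ and its inverse are bounded, so $f'$ is of the kind considered above, with $V'^d=V^d/p_0$. By \eqref{eq:weight} and \eqref{eq:nu} we may insert the factor $\nu(t)$ into the sum over $t$ defining $\sum fD$. Hence
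\begin{equation}\label{eq:extract}
\sum_xf(x)D(x)\approx\EE_\varpi\,p\sum_{t\equiv r'\ (q)}W(\varpi t/T)D(\pi aN(t))\approx\EE_\varpi\,p\sum_xf'(x)D(\pi x).
\end{equation}
In the last step we changed the weight by $O(R^{O(1)}/Q)$.

The same relation holds for the models. Indeed, $f_Q(x)$ is $\fJ(x/V)$ times a sum of $O(Q^2)$ characters with bounded coefficients. The proof of \eqref{eq:nu} also applies to $\fJ(x/V)(\EE_\varpi\,p1_{\pi\mid x}-1)$. So \eqref{eq:dual} gives
$$\sum_xf_Q(x)D(x)\approx\EE_\varpi\,p\sum_xf_Q(\pi x)D(\pi x).$$
If $\Nm\fm\le Q$, then $\fm$ is prime to $p$, and the substitution $t\mapsto\varpi t$ shows that $A_\fm(\pi x)=A'_\fm(x)$. Similarly $\fJ(\pi_0x/V)=\fJ'(x/V')$, where $\pi_0=N_{K/k}\varpi_0$. It follows that $f_Q(\pi x)=f_Q'(x)+O(R^{O(1)}B^\eps/Q)$. Subtracting from \eqref{eq:extract}, we obtain
$$\sum_x(f-f_Q)(x)D(x)\approx\EE_\varpi\,p\sum_x\big((f'-f'_{Q_1})+(f'_{Q_1}-f'_Q)\big)(x)D(\pi x).$$
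The first difference contributes at most $V^d(RQ)^{O(1)}$ times \eqref{eq:claim}. This is acceptable, because $Q$ was chosen last. The second is acceptable by Lemma~\ref{lem:model}(ii) and \eqref{eq:dual}, since $x\mapsto D(\pi x)$ is a correlation sequence of order $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:norm}}
Suppose first that $W=W_0W_1\cdots W_n$, with $W_1,\dots,W_n$ as in Section~\ref{sec:model} and $W_0$ supported in $|w|\le2$. Our sum is then
$$\sum_{w\equiv r\ (q)}W_0(w/T)\sum_b\prod_if_i(b+P_i(w)).$$
By Lemmas~\ref{lem:concat} and~\ref{lem:uniform}, and the pointwise bounds of Lemma~\ref{lem:local}, we may replace the $f_i$ by the $f_{i,Q}$ one at a time. Lemma~\ref{lem:model}(i) completes this case.

In general, take a partition of unity by products of tent functions of width $\eta$. Up to an error $O(R\eta)$ supported in $|t|\le2$, it expresses $W$ as a sum of $\eta^{-O(1)}$ product weights. Discard those whose support meets a set $\Nm t_i\le\eta$. They are supported where $\Nm t_i\ll\eta$. To the others we apply the first case, with $O(R/\eta)$ in place of $R$.

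These changes alter the sum by $O(R\eta\cH B^\eps)$. Indeed, by the divisor bound, $w$ and any one $\Nm t_i$ determine $t$ up to $O(B^\eps)$ possibilities. They alter the integral by $O(R^{O(1)}\eta^c\cH)$ for some $c>0$. This follows from \eqref{eq:leray} and H\"older's inequality in $b$, because the image under $N_i$ of Lebesgue measure on $|t_i|\le2$ has density $O(\prod_{v\mid\infty}(1+|\log|x|_v|)^{O(1)})$. Finally $\fS\ll R^{O(1)}$ by \eqref{eq:series}. Taking $1/\eta$ to be a small power of $B$ proves the theorem. \qed

\section{Useful results}\label{sec:useful}
From now on $X$ is as in Theorem~\ref{thm:main}.

\subsection{Universal torsors}\label{sec:torsors}
Let $G$ be the torus with character group $\Pic\overline X$, and let $s_G$ be the order of the kernel of $H^1(k,G)\to\prod_vH^1(k_v,G)$. We need the following results of descent theory \cite{CTS87}, \cite[Chapters 5 and 6]{Sko01}. Only finitely many universal torsors $\cT\to X$ have adelic points, and $X(k)$ is the disjoint union of the sets $\cT(k)/G(k)$. Since $\Br\overline X=0$, a point of $X(\Ad)$ lifts to some universal torsor if and only if it lies in $X(\Ad)^{\Br}$. It then lifts to exactly $s_G$ of them.

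Identify $\fa$ with the real span of the $k$-cocharacters of $G$, and embed $\RR_{>0}$ diagonally in $k_\infty^\times$. This gives a homomorphism $y\mapsto e^y$ from $\fa$ to $G(k_\infty)$. We normalise it so that the character $\chi_L$ attached to $L\in\Pic X$ satisfies $|\chi_L(e^y)|_\Ad=e^{\langle y,L\rangle}$. Let $dg$ be an invariant top form on $G$, and give $G(\Ad)$ the measure $(\mathcal L^*)^{-1}|dg|_\infty\prod_\fp\mathcal L_\fp(1)|dg|_\fp$. The quotient $G(\Ad)/G(k)e^\fa$ is compact, and Ono's theorem \cite{Ono63} states that
\begin{equation}\label{eq:ono}
\vol\big(G(\Ad)/G(k)e^\fa\big)=\beta(X)/s_G.
\end{equation}

Number the points of $\Sigma$ from $0$ to $n$, so that fibres $1,\dots,n$ are reduced. Let $D_j$, for $j\in J$, be the $k$-irreducible components of $X\setminus U$. Let $K_j$ be the field of definition of a geometric component of $D_j$. For $i\ge1$ let $J_i$ index the components of the $i$th fibre, and let $J_0$ contain the remaining indices. The fibre numbered $0$ is $\sum_{j\in J_0}l_jD_j$, where $l_j=0$ if $D_j$ dominates $\PP^1$. We write $\mathfrak f$ for the class of a fibre.

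\begin{lemma}\label{lem:cox}
Every universal torsor $\cT$ is an open subset of a variety $Y$, with coordinates $t_j\in K_j$, given by
\begin{equation}\label{eq:cox}
a_iN_i=b+c_iN_0\qquad(1\le i\le n).
\end{equation}
Here the $a_i\in\fo$ are non-zero, the $c_i\in\fo$ are distinct, and
$$N_0=\prod_{j\in J_0}N_{K_j/k}(t_j)^{l_j},\qquad N_i=\prod_{j\in J_i}N_{K_j/k}(t_j).$$
The preimage of $D_j$ is $N_{K_j/k}(t_j)=0$. The set $Y\setminus\cT$ is cut out by monomials in the conjugates of the $t_j$, and these monomials have no common factor. The $D_j$ generate the effective cone, and the class
$$-K_X=\mathfrak f+\sum_{j\in J_0}D_j$$
is big.
\end{lemma}
\begin{proof}
Let $Y=\Spec H^0(\cT,\cO_\cT)$, which over $\overline k$ is the spectrum of the Cox ring. By Hausen and S\"u\ss{} \cite[Theorem 1.3]{HS10}, that ring is generated by the canonical sections of the geometric components of the $D_j$. Its ideal of relations is generated by the linear relations among the $n+1$ monomials defining the fibres over $\Sigma$. These monomials are pairwise non-proportional and span a plane.

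By Hilbert's Theorem 90, we may choose the section $t_j$ of one component of $D_j$ over $K_j$, and use its conjugates for the other components. The monomials are then $N_0,\dots,N_n$. They are defined over $k$, and hence so are their linear relations. Expressing each $N_i$ in terms of $N_0$ and $N_1$, and clearing denominators, gives \eqref{eq:cox}.

The set $Y\setminus\cT$ is cut out by the monomials of any fixed very ample degree \cite[\S1.6.3]{ADHL15}. They have no common factor, since a very ample system has no fixed component. The geometric effective cone is generated by the degrees of the generators, and averaging over the Galois group gives the statement over $k$.

As $Y$ is a complete intersection and $\cT$ is smooth, the Leray form of \eqref{eq:cox} is regular and nowhere zero on $\cT$. Its weight is therefore $-K_X$. This weight is $\mathfrak f+\sum_JD_j-n\mathfrak f$, which is the stated class. Since $n\mathfrak f=\sum_{j\notin J_0}D_j$, it is a combination of all the $D_j$ with positive coefficients, and so it is big.
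\end{proof}

Put $\ell_j(y)=\langle y,D_j\rangle$, so that $\cC=\{y:\ell_j(y)\ge0\text{ for all }j\}$. The element $e^y$ multiplies $t_j$ by the real number $\exp(\ell_j(y)/[K_j:\QQ])$. For $j\notin J_0$ we use the lattice $\cO_{K_j}$. For $j\in J_0$ we use a free $\fo$-submodule of finite index in it. Then \eqref{eq:cox} has the shape \eqref{eq:Y}, with $w=(t_j)_{j\in J_0}$.

\subsection{Volumes of polytopes}
Let $L$ be big, and write $L(y)=\langle y,L\rangle$. This form is positive on $\cC\setminus\{0\}$. For $z>0$ put $\xi_z(y)=(\min\{\ell_j(y),z\})_{j\in J}$.

\begin{lemma}\label{lem:polytope}
There is a constant $C_0$ such that, for every $z>0$ and every bounded Borel function $\Theta$, the integral
$$I(u)=\int_{y\in\cC,\ L(y)\le u}\Theta(\xi_z(y))\,dy$$
is a polynomial in $u$ for $u\ge C_0z$.
\end{lemma}
\begin{proof}
Divide $\cC$ according to the set $J'=\{j:\ell_j(y)<z\}$. Write $y=y_1+y_2$, with $y_2$ in the common kernel of the $\ell_j$ for $j\in J'$, and $y_1$ in a fixed complement. Then $y_1=O(z)$, and the integrand depends only on $y_1$. For fixed $y_1$, the variable $y_2$ ranges over the polytope
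$$\ell_j(y_2)\ge z-\ell_j(y_1)\quad(j\notin J'),\qquad L(y_2)\le u-L(y_1).$$
Its possible vertices are linear functions of $(y_1,z,u)$. The signs of finitely many fixed linear forms in $(y_1,z,u)$ determine which of them are vertices, and which inequalities are tight at each. These signs do not change with $u$ once $u\ge C_0z$. In that range a fixed triangulation shows that the volume is a polynomial in $u$ of degree at most $\rho$. It remains to integrate over $y_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We count points with all their heights prescribed, in the spirit of \cite{Pey21}. We shall see that the resulting density depends only on the sizes of those torsor variables which are small. By Lemma~\ref{lem:polytope} this forces the main term to be a polynomial.

\subsection{Passing to the torsors}
Fix a universal torsor with $\cT(\Ad)\ne\emptyset$, and let $\cT^\circ$ be the preimage of $U$. A local section $s$ of $L$ is a function on an open subset of $\cT$ of weight $\chi_L$. For $t$ above $x$ put $h_v(t)=|s(t)|_v/\|s(x)\|_v$, and let $h=\prod_vh_v$. Then $h$ is a $G(k)$-invariant function on $\cT(\Ad)$ which induces $H_L$, and $h(e^yt)=e^{L(y)}h(t)$. We must estimate
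$$\mathcal N(u)=\#\{t\in\cT^\circ(k)/G(k):h(t)\le e^u\}.$$

Call a function on $\cT(\Ad)$ \emph{tame} if it is locally a Lipschitz function of $t_\infty$ alone. The function $h$ is tame. Let $\fa_0=\ker L$, with the measure for which $dy=dy_0\,dL$. The group $G(k)e^{\fa_0}$ acts properly on $\cT(\Ad)$. The set $|\log h|\le1$ has compact quotient, since $G(\Ad)/G(k)e^\fa$ and the image of $\cT(\Ad)$ in $X(\Ad)$ are compact. So there is a tame, compactly supported $\Phi\ge0$ with
$$\sum_{\gamma\in G(k)}\int_{\fa_0}\Phi(\gamma e^{-y_0}t)\,dy_0=1\qquad\text{when }|\log h(t)|\le1.$$
To find one, start from a function for which the left side, say $I(t)$, is at least $1$ on this set, and divide by $\max\{1,I\}$.

For $0<\eta\le1$ put $\Phi_\eta=\eta^{-1}\Phi\max\{0,1-|\log h|/\eta\}$. Then for all $t$ we have
\begin{equation}\label{eq:unity}
\sum_{\gamma\in G(k)}\int_\fa\Phi_\eta(\gamma e^{-y}t)\,dy=1.
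\end{equation}
Define
$$F_\eta(y)=e^{\langle y,K_X\rangle}\sum_{t\in\cT^\circ(k)}\Phi_\eta(e^{-y}t),\qquad\mathcal N_\eta(u)=\int_{L(y)\le u}F_\eta(y)e^{\langle y,-K_X\rangle}\,dy.$$
By \eqref{eq:unity} we have
\begin{equation}\label{eq:sandwich}
\mathcal N_\eta(u-\eta)\le\mathcal N(u)\le\mathcal N_\eta(u+\eta).
\end{equation}

We make two normalisations. There is a $k$-cocharacter of $G$ which is positive on every $D_j$. Translating $\Phi$ by its value at a suitable integer, we may assume that the support is integral at every prime. Next, translating $\Phi$ and $h$ by an element of $e^\fa$, we may assume that the archimedean components of the support lie in any prescribed neighbourhood of $0$. This multiplies $h$ by a constant, which only rescales $B$ and has the corresponding effect on Peyre's constant.

Fix a sufficiently divisible integer $q$. Call a rational prime $p\nmid q$ \emph{bad} for an integral point $t$ of $Y$ if, for some $\fp\mid p$, the monomials cutting out $Y\setminus\cT$ all vanish at $t$ modulo a prime above $\fp$. This depends only on $t$ modulo $p$. Then $\Phi_\eta$ is supported on integral points with no bad prime. At such a point it equals $W_r(t_\infty)$, where $r$ is the class of $t$ modulo $q$. Each $W_r$ extends from $Y(k_\infty)$ to the ambient space, with supremum $O(\eta^{-1})$ and Lipschitz norm $O(\eta^{-2})$. We may take it to be supported where $|t|\le1$ and all $\Nm t_j\le1$. In particular $F_\eta$ is supported in $\cC$.

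\subsection{The coprimality conditions}
Put $\lambda=\log B$ and $\cC_\lambda=\{y\in\cC:L(y)\le3\lambda\}$. For $y\in\cC_\lambda$, let $\cB(y)$ be the set of $t\in Y(\fo)$ with $|e^{-y}t|\le1$ and all $t_j\ne0$.

\begin{lemma}\label{lem:tail}
We have $\#\cB(y)\ll B^\eps e^{\langle y,-K_X\rangle}$. For $Z\ge1$, the number of $t\in\cB(y)$ whose bad primes have product greater than $Z$ is $O(B^\eps Z^{-1/n}e^{\langle y,-K_X\rangle})$.
\end{lemma}
\begin{proof}
Put $n_i(t)=\prod_{j\in J_0\cup J_i}\Nm t_j$. By Lemma~\ref{lem:cox} this positive integer is $O(e^{\langle y,-K_X\rangle})$. By the divisor bound it determines the $t_j$ with $j\in J_0\cup J_i$ up to $O(B^\eps)$ possibilities. By \eqref{eq:cox} the same then holds for all of $t$. This proves the first bound.

Suppose that $p$ is bad because of $\fp$. We may assume that $p$ is unramified in all the fields involved, and prime to the $a_i$ and the $c_i-c_{i'}$. The monomials have no common factor, so at least two of the conjugates of the $t_j$ vanish modulo one prime above $\fp$. If they belong to $J_i$ and $J_{i'}$ with $0<i<i'$, then \eqref{eq:cox} gives $\fp\mid N_0$. So in every case
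\begin{equation}\label{eq:bad}
\fp^2\ \Big|\ N_i\prod_{j\in J_0}N_{K_j/k}(t_j)\qquad\text{for some }i\ge1.
\end{equation}
If the bad primes have product greater than $Z$, it follows that $u^2\mid n_i(t)$ for some $i$ and some integer $u>Z^{1/n}$. Summing over $u$ gives the second bound.
\end{proof}

Let $J_L$ be the set of $j$ for which $D_j$ lies in the smallest face containing $a_LL+K_X$. We can write
\begin{equation}\label{eq:adjoint}
\langle y,-K_X\rangle=a_LL(y)-\sum_{j\in J_L}\gamma_j\ell_j(y),\qquad\gamma_j>0.
\end{equation}
Note that $a_L>0$, since $-K_X$ is big. Lemma~\ref{lem:tail} gives the first of the bounds
\begin{equation}\label{eq:trivial}
F_\eta(y)\ll\eta^{-1}B^\eps\quad(y\in\cC_\lambda),\qquad\mathcal N(u)\ll e^{(a_L+\eps)u},
\end{equation}
and the second follows from \eqref{eq:sandwich} with $\eta=1$.

\subsection{Fixing the small variables}
Let $J'\subset J$, and fix non-zero integral values $t'=(t_j)_{j\in J'}$. Let $Y(t')$ be the resulting slice of $Y$. We call $J'$ \emph{admissible} in the following two cases.
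\begin{itemize}
\item Each of $N_0,\dots,N_n$ involves a variable outside $J'$. Then $Y(t')$ has the shape \eqref{eq:Y}, and we give it the measures $\sigma_v$.
\item None of them does. Then $Y(t')$ is empty or a vector space, and we let $\sigma_v$ be Haar measure.
\end{itemize}
Let $F_\eta(y;r,t')$ be the contribution of this slice and of the class $r$ to $F_\eta(y)$. Put
$$\fI(y;r,t')=e^{\langle y,K_X\rangle}\int_{Y(t')(k_\infty)}W_r(e^{-y}t)\,d\sigma_\infty.$$
Suppose that $\ell_j(y_1)=0$ for all $j\in J'$. In both cases $e^{y_1}$ preserves the slice, and by Lemma~\ref{lem:cox} it multiplies $\sigma_\infty$ by $e^{\langle y_1,-K_X\rangle}$. Hence \emph{$\fI$ depends on $y$ only through the $\ell_j(y)$ with $j\in J'$}.

Write $\sigma_{\mathrm{fin}}=\prod_\fp\sigma_\fp$, and put
$$\fS_Z(r,t')=\sum_{\substack{u\le Z\\(u,q)=1}}\mu(u)\,\sigma_{\mathrm{fin}}\{t\in Y(t')(\widehat\fo):t\equiv r\ (q),\text{ every }p\mid u\text{ is bad}\}.$$
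For fixed $t'$ and almost all $\fp$, the integral points of the slice which satisfy \eqref{eq:bad} have measure $O(\Nm\fp^{-3/2})$. In the first case this is because they project to a set of pairs $(b,w)$ of measure $O(\Nm\fp^{-2})$, while the density in \eqref{eq:leray} has bounded fourth moment by Lemma~\ref{lem:local}. In the second case their measure is $O(\Nm\fp^{-2})$.

Together with Lemma~\ref{lem:model}(i), this shows that $\fS_Z(r,t')$ tends to a limit $\fS(r,t')$ as $Z\to\infty$. The limit is the measure of the points in the class $r$ with no bad prime. It is an absolutely convergent product. So it is positive if the slice has such a point with all $N_{K_j/k}(t_j)$ non-zero at every prime.

\begin{lemma}\label{lem:slice}
Given $\kappa>0$, there are $\kappa'\in(0,\kappa)$ and $\delta>0$ with the following property for large $B$. Let $\eta\ge B^{-\delta}$ and $y\in\cC_\lambda$. Suppose that $\ell_j(y)\le\kappa'\lambda$ for $j\in J'$, and $\ell_j(y)\ge\kappa\lambda$ for $j\notin J'$. Then $J'$ is admissible, and with $Z=B^{\kappa'}$ we have
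$$\sum_{r,t'}\big|F_\eta(y;r,t')-\fS_Z(r,t')\fI(y;r,t')\big|\ll B^{-\delta}.$$
\end{lemma}
\begin{proof}
If some $N_i$ has all its variables in $J'$, then $\langle y,\mathfrak f\rangle\ll\kappa'\lambda$. Every $t_j$ occurring in one of $N_0,\dots,N_n$ has $\ell_j(y)\le\langle y,\mathfrak f\rangle$. So $J'$ is admissible when $\kappa'$ is small.

Detect the absence of bad primes by M\"obius inversion. By Lemma~\ref{lem:tail} and the divisor bound, restricting to $u\le Z$ causes a total error $O(\eta^{-1}B^\eps Z^{-1/n})$. Now fix $t'$, $u$ and the class of $t$ modulo $qu$. There are $B^{O(\kappa')}$ choices.

In the second admissible case we use \eqref{eq:riemann}. In the first we use Theorem~\ref{thm:norm}, with $T=e^y$, with $M=e^{\langle y,\mathfrak f\rangle/d}$, and with some $R\ll\eta^{-2}B^{O(\kappa')}$. Here $\cH\le e^{\langle y,-K_X\rangle}$. Points at which some $t_j$ with $j\in J_0\setminus J'$ vanishes may be included, since the trivial bound for them saves a power $B^{c\kappa}$. Each choice thus gives an error $O(B^{-\delta_1})$, where $\delta_1>0$ depends on $\kappa$ but not on $\kappa'$ or $\delta$, provided that these are small. Take $\kappa'$ small in terms of $\delta_1$, and then $\delta$ small in terms of $\kappa'$.
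\end{proof}

\begin{lemma}\label{lem:stable}
Given $\kappa>0$, there is $\delta>0$ such that
$$F_\eta(y)=F_\eta(y')+O(B^{-\delta})$$
whenever $\eta\ge B^{-\delta}$ and $y,y'\in\cC_\lambda$ satisfy $\xi_{\kappa\lambda}(y)=\xi_{\kappa\lambda}(y')$.
\end{lemma}
\begin{proof}
Put $\kappa_0=\kappa$ and $\kappa_{i+1}=\kappa_i'$, in the notation of Lemma~\ref{lem:slice}. For some $i\le\#J$, none of the numbers $\ell_j(y)/\lambda$ lies in $(\kappa_{i+1},\kappa_i)$. That lemma then applies to $y$ and $y'$ with the same $\kappa_i$ and the same $J'$. We have $\ell_j(y)=\ell_j(y')$ for $j\in J'$, so the two main terms are equal.
\end{proof}

\subsection{The polynomial}
In this subsection $\delta>0$ may decrease from line to line. Fix a small $\kappa\le1/(2C_0)$, put $z=\kappa\lambda$, and take $1/\eta$ to be a small power of $B$. If $\xi\in\xi_z(\cC_\lambda)$ and $\xi_j<z$ for all $j\in J_L$, put
$$\Theta(\xi)=\exp\Big(-\sum_{j\in J_L}\gamma_j\xi_j\Big)\min\{F_\eta(y):y\in\cC_\lambda,\ \xi_z(y)=\xi\}.$$
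Put $\Theta(\xi)=0$ otherwise. This is a Borel function, as $F_\eta$ is continuous. By Lemma~\ref{lem:stable}, \eqref{eq:adjoint} and \eqref{eq:trivial}, we have
$$F_\eta(y)e^{\langle y,-K_X\rangle}=e^{a_LL(y)}\big(\Theta(\xi_z(y))+O(B^{-\delta})\big)\qquad(y\in\cC_\lambda).$$

The function $I(u)$ of Lemma~\ref{lem:polytope} is a polynomial for $u\ge\lambda/2$. The forms $\ell_j$ with $j\in J_L$ span a space of dimension $\rho-b_L$, and they are at most $z$ on the support of the integrand. So this polynomial has degree at most $b_L$. Let $P_\lambda$ be the polynomial, of degree at most $b_L-1$, with $P_\lambda'+a_LP_\lambda=I'$.

On $[\lambda/2,3\lambda]$ the polynomial $I$ is $O(\eta^{-1}B^\eps)$. By interpolation, so are its derivatives, and hence so is $P_\lambda$. The region $L(y)\le\lambda/2$ contributes $O(\eta^{-1}B^{a_L/2+\eps})$ to $\mathcal N_\eta$. Integrating $e^{a_Lu}I'(u)$ from $\lambda/2$ therefore gives
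$$e^{-a_Lu}\mathcal N_\eta(u)=P_\lambda(u)+O(B^{-\delta})\qquad(\lambda-1\le u\le3\lambda).$$
Now \eqref{eq:sandwich} and \eqref{eq:trivial} show that $P_\lambda\ll B^\eps$ on this interval, and hence that $P_\lambda'\ll B^\eps$. Using \eqref{eq:sandwich} once more, we obtain
\begin{equation}\label{eq:window}
e^{-a_Lu}\mathcal N(u)=P_\lambda(u)+O(e^{-\delta\lambda})\qquad(\lambda\le u\le2\lambda).
\end{equation}

Let $\lambda$ run through the integers. By \eqref{eq:window}, the difference $P_{\lambda+1}-P_\lambda$ is $O(e^{-\delta\lambda})$ on $[\lambda+1,2\lambda]$, and so its coefficients are too. Thus $P_\lambda$ converges exponentially fast to a polynomial $P_\cT$, and
$$\mathcal N(u)=e^{a_Lu}\big(P_\cT(u)+O(e^{-\delta u})\big).$$
Summing over the torsors proves the asymptotic formula of Theorem~\ref{thm:main}, with $P_L=\sum_\cT P_\cT$ of degree at most $b_L-1$.

\subsection{The local densities}
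Suppose first that $L=-K_X$, so that $a_L=1$, $b_L=\rho$ and $J_L=\emptyset$. We identify the constant by the method of Salberger \cite{Sal98}. As $u\to\infty$, we have $\xi_z(y)=(z,\dots,z)$ on all but a vanishing proportion of the region defining $I(u)$. So the coefficient of $u^{\rho-1}$ in $P_\lambda$ is $\alpha(X)\Theta(z,\dots,z)$.

Let $\sigma=\sigma_\infty\sigma_{\mathrm{fin}}$, which is a measure on $\cT(\Ad)$. Since $\kappa$ is small, $(z,\dots,z)$ lies in $\xi_z(\cC_\lambda)$. Lemma~\ref{lem:slice} with $J'=\emptyset$ shows that, as $\lambda\to\infty$,
$$\Theta(z,\dots,z)=(1+o(1))\int_{\cT(\Ad)}\Phi_\eta\,d\sigma+o(1).$$
We have $h=1+O(\eta)$ on the support of $\Phi_\eta$, and $h^{-1}\sigma$ is invariant under $G(\Ad)$. By \eqref{eq:unity}, the limit of $\Theta(z,\dots,z)$ is therefore the volume of $\cT(\Ad)/G(k)e^\fa$ for the measure $h^{-1}\sigma$.

Let $s$ be a non-vanishing local section of $-K_X$, with dual top form $s^{-1}$. The Leray form equals $s(t)\,dg\wedge s^{-1}$, up to a fixed element of $k^\times$ which we may ignore by the product formula. So $h_v^{-1}\sigma_v$ is the measure $|dg|_v$ along the fibres, integrated against $\|s\|_v|s^{-1}|_v=\tau_v$ on the base. The convergence factors for $G$ and for $X$ cancel. By \eqref{eq:ono}, our volume is $\beta(X)/s_G$ times the $\tau$-measure of the image of $\cT(\Ad)$. These images cover $X(\Ad)^{\Br}$ exactly $s_G$ times. Hence the coefficient of $u^{\rho-1}$ in $P_{-K_X}$ is $c_X$. It is positive, since $X(\Ad)^{\Br}$ is open and non-empty.

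It remains to show that $\deg P_L=b_L-1$ for general $L$. The set $J_L$ is admissible: if a face contains all the components of one fibre, then it contains $\mathfrak f$, and hence the components of every fibre. The anticanonical case shows that $U(k)\ne\emptyset$. So by \eqref{eq:unity} there are a torsor $\cT$, a point $t^0\in\cT^\circ(k)$ and $y^0\in\fa$ with $\Phi_1(e^{-y^0}t^0)>0$.

Take $\eta=1$, $r\equiv t^0\pmod q$ and $t'=(t^0_j)_{j\in J_L}$. Then $\fS(r,t')>0$. Also $\fI(y;r,t')\gg1$ whenever $\ell_j(y)$ is close enough to $\ell_j(y^0)$ for all $j\in J_L$. By Lemma~\ref{lem:slice}, for large $\lambda$ we have $F_1(y)\gg1$ for all such $y$ which also satisfy
$$\ell_j(y)\ge\kappa\lambda\quad(j\notin J_L),\qquad\lambda-1\le L(y)\le\lambda.$$
The face of $\cC$ on which the $\ell_j$ with $j\in J_L$ vanish has dimension $b_L$, and the other $\ell_j$ are positive on its relative interior. So for small $\kappa$ these $y$ form a set of volume $\gg\lambda^{b_L-1}$. By \eqref{eq:sandwich} and \eqref{eq:adjoint}, we get $\mathcal N(\lambda+1)\gg e^{a_L\lambda}\lambda^{b_L-1}$. This completes the proof of Theorem~\ref{thm:main}. \qed

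\end{document}
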